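\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb R}
\newcommand{\nn}{\mathbf n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\title[A local Bernstein theorem for self-shrinkers]{A Local Bernstein Theorem For Self-shrinkers, And Counterexamples In Higher Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a properly embedded self-shrinker in $\Real^{n+1}$ which contains a graph over the ball of radius $\sqrt{2n}+5$ about the origin is a hyperplane. The round sphere shows that radius $\sqrt{2n}$ is not enough. L.~Wang obtained this conclusion for entire graphs, and Guang and Zhu for self-shrinkers that are graphical in a large ball, when $n\le 6$ and with a radius depending on an entropy bound. We need no restriction on the dimension and no entropy bound. We also show that Wang's theorem fails in higher codimension, even for graphs with bounded gradient.
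\end{abstract}
\maketitle

\section{Introduction}
We show in this note that the Bernstein theorem for self-shrinkers is decided inside a ball whose radius exceeds that of the shrinking sphere by an absolute constant, and that it does not extend to arbitrary codimension. A hypersurface $\Sigma\subset\Real^{n+1}$ with unit normal $\nn$ and mean curvature $H=\operatorname{div}\nn$ is a self-shrinker if
\begin{equation}\label{shrinker}
H=\tfrac12\langle x,\nn\rangle .
\end{equation}
Equivalently, $\sqrt{-t}\,\Sigma$, $t<0$, is a mean curvature flow. By Huisken's monotonicity formula \cite{H}, such flows model singularities. Their complexity is measured by the entropy of Colding and Minicozzi \cite{CM},
\[
\lambda(\Sigma)=\sup_{x_0\in\Real^{n+1},\ \tau>0}\ (4\pi\tau)^{-\frac n2}\int_\Sigma e^{-\frac{|x-x_0|^2}{4\tau}}.
\]

Ecker and Huisken \cite{EH1} proved that an entire self-shrinking graph of polynomial growth is a hyperplane, and Wang \cite{W} removed the growth condition. Her proof rests on the inequality
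\begin{equation}\label{stable}
\int_\Sigma |A|^2\phi^2e^{-\frac{|x|^2}{4}}\le\int_\Sigma|\nabla\phi|^2e^{-\frac{|x|^2}{4}},
\end{equation}
where $A$ is the second fundamental form. An open subset of $\Sigma$ is called \emph{$\frac12$-stable} if \eqref{stable} holds for all Lipschitz $\phi$ compactly supported in it. Ding, Xin and Yang \cite{DXY} extended Wang's theorem to properly immersed self-shrinkers whose Gauss map omits a closed half of an equator, which is still a condition on all of $\Sigma$. Guang and Zhu \cite{GZ1} found a local version: for $2\le n\le 6$ there is a radius $R(n,\lambda_0)$ such that an embedded self-shrinker with $\lambda(\Sigma)\le\lambda_0$ which is graphical, or just $\frac12$-stable, in the ball of that radius is a hyperplane. In \cite{GZ2} they treated graphs in all dimensions, with a radius that depends in addition on a gradient bound. Their arguments use pointwise curvature estimates and compactness. We remove the dimension restriction, the entropy bound and the gradient bound, and determine the radius up to an additive constant.

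The reason that the radius $\sqrt{2n}+5$ suffices is that every proper self-shrinker, whatever its entropy, has more than $99\%$ of its Gaussian area in that ball. Li and Zhao \cite{LZ} recently bounded the entropy in terms of the Gaussian integral of $|A|^2$ by applying the Poincar\'e inequality of Brendle and Tsiamis \cite{BT} to the unit normal. We localize their argument and find that $\frac12$-stability in the ball forces $\lambda(\Sigma)<1.01$. We then prove that a non-flat self-shrinker has $\lambda(\Sigma)>1+\frac1{96}$ \emph{in every dimension}. The regularity theorems of Brakke \cite{B} and White \cite{Wh} give such a gap with a constant depending on $n$, and sharp gaps are known for closed self-shrinkers \cite{CIMW} and for $n=2$ \cite{BW}. We do not know of an earlier dimension-free gap for general properly embedded self-shrinkers.

In what follows, $B_r\subset\Real^{n+1}$ and $\cB_r\subset\Real^n$ are the open balls of radius $r$ about the origin; $\nabla$ and $\Delta$ are taken on the hypersurface; $Ae=\partial_e\nn$, so that $H=\operatorname{tr}A$; and tensors carry the Hilbert--Schmidt norm. Self-shrinkers are smooth, connected and without boundary. Our main theorem is the following.

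\begin{thm}\label{Thm1}
Let $\Sigma\subset\Real^{n+1}$ be a properly embedded self-shrinker, $n\ge1$, and let $R=\sqrt{2n}+5$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\Sigma$ contains the graph of a smooth function $u:\cB_R\to\Real$;
\item[(b)] $\langle\nn,v\rangle>0$ on some component of $\Sigma\cap B_R$, for some $v\in\Real^{n+1}$;
\item[(c)] some component of $\Sigma\cap B_R$ is $\frac12$-stable.
\end{enumerate}
Then $\Sigma$ is a hyperplane through the origin.
\end{thm}

\begin{rem}
An entire graph is properly embedded, so (a) contains Wang's theorem. The sphere of radius $\sqrt{2n}$ is a self-shrinker containing a graph over $\cB_{\sqrt{2n}}$, so the constant $5$ cannot be replaced by $0$. We do not know its best value. Embeddedness cannot be dropped. Indeed, among the closed curves of Abresch and Langer \cite{AL} there are some which pass arbitrarily close to the origin, and hence follow a line for an arbitrarily long distance. After a rotation, their products with $\Real^{n-1}$ satisfy (a).
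\end{rem}

In higher codimension, the graph of $u:\Real^n\to\Real^m$ is a self-shrinker exactly when
\begin{equation}\label{system}
\sum_{i,j=1}^n g^{ij}u_{x_ix_j}=\frac12\Big(\sum_{i=1}^n x_iu_{x_i}-u\Big),\qquad g_{ij}=\delta_{ij}+\langle u_{x_i},u_{x_j}\rangle .
\end{equation}
Entire solutions are known to be linear under additional assumptions: for Lagrangian graphs \cite{CCY}, when $\sqrt{\det g}<3$ \cite{DXY} (see also \cite{DW}), and under conditions on the Jacobian when $n=m=2$ \cite{Z}. Our second theorem shows that some assumption is necessary, and that a gradient bound is not enough. It leaves open the cases $n=2,3$ and $m=2,3,4$.

\begin{thm}\label{Thm2}
For all $n\ge4$ and $m\ge5$, the system \eqref{system} has smooth nonlinear solutions $u:\Real^n\to\Real^m$ with bounded gradient.
\end{thm}

\section{Proof of Theorem \ref{Thm1}}
Let $\Sigma$ be a properly embedded self-shrinker and let $R=\sqrt{2n}+5$. We recall the known facts that we use. By \cite{DX}, $\operatorname{Vol}(\Sigma\cap B_r)=O(r^n)$ as $r\to\infty$. Hence, by Lemma 7.10 of \cite{CM}, the supremum defining $\lambda(\Sigma)$ is attained at $x_0=0$, $\tau=1$, so that
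\[
d\mu=\lambda(\Sigma)^{-1}(4\pi)^{-\frac n2}e^{-\frac{|x|^2}{4}}\,d\mathrm{vol}
\]
is a probability measure on $\Sigma$. The operator $\cL=\Delta-\frac12\langle x,\nabla\,\cdot\,\rangle$ is symmetric with respect to $\mu$, and by \cite{CM}, for every constant vector $v$,
\begin{equation}\label{ident}
\cL x_i=-\tfrac12x_i,\qquad \cL|x|^2=2n-|x|^2,\qquad \cL\langle\nn,v\rangle=-|A|^2\langle\nn,v\rangle .
\end{equation}
Theorem 1.1 of Brendle and Tsiamis \cite{BT}, proved for closed $\Sigma$ in \cite{DX}, states that on every properly embedded self-shrinker
\begin{equation}\label{poincare}
\int_\Sigma\phi^2\,d\mu-\Big(\int_\Sigma\phi\,d\mu\Big)^2\le4\int_\Sigma|\nabla\phi|^2\,d\mu
\end{equation}
whenever $\phi\in H^1_{\rm loc}(\Sigma)$ and $\phi,|\nabla\phi|\in L^2(\mu)$.

First, we construct a cut-off function whose energy is small relative to its mass, uniformly in $n$ and $\Sigma$. Put
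\[
\theta=\frac{\sqrt{2n}}R,\qquad a=\frac{1-\theta}4,\qquad \psi=e^{a(|x|^2-R^2)},\qquad \eta=\max\{1-\psi,0\},
\]
and let $\sigma=e^{-25/4}$. Note that $\sigma<\frac1{510}$.

\begin{lem}\label{Lem1}
We have $\int_\Sigma\eta^2\,d\mu\ge1-2\sigma$. Moreover, each component $\Gamma$ of $\Sigma\cap B_R$ satisfies
\begin{equation}\label{energy}
\int_\Gamma|\nabla\eta|^2\,d\mu\le\sigma\int_\Gamma\eta^2\,d\mu .
\end{equation}
\end{lem}
\begin{proof}
By \eqref{ident} and $|\nabla|x|^2|\le2|x|$,
\[
\cL\psi\le a\psi\big(2n-|x|^2+4a|x|^2\big)=\theta\psi\cdot a\big(\sqrt{2n}\,R-|x|^2\big).
\]
Since $a(R^2-\sqrt{2n}\,R)=\frac14(R-\sqrt{2n})^2=-\log\sigma$, the right hand side equals $\theta\psi\log(\sigma/\psi)$. Using $\log s\le s-1$, we get
\begin{equation}\label{Lpsi}
\cL\psi\le\theta(\sigma-\psi).
\end{equation}
As $a<\frac14$, the volume growth shows that $\psi$, $|\nabla\psi|$ and $\cL\psi$ are $\mu$-integrable. Thus $\int\cL\psi\,d\mu=0$, and so $\int\psi\,d\mu\le\sigma$. The first claim follows because $\eta^2\ge1-2\psi$.

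Let $\eta_\Gamma$ equal $\eta$ on $\Gamma$ and $0$ on the rest of $\Sigma$. It is Lipschitz, and it has compact support because $\Sigma$ is proper. On $\Gamma$ we have $\sigma-\psi\le\sigma(1-\psi)=\sigma\eta$. Hence, by \eqref{Lpsi},
\[
\int_\Gamma|\nabla\eta|^2\,d\mu=-\int_\Sigma\langle\nabla\eta_\Gamma,\nabla\psi\rangle\,d\mu=\int_\Sigma\eta_\Gamma\,\cL\psi\,d\mu\le\sigma\int_\Gamma\eta^2\,d\mu .\qedhere
\]
\end{proof}

\begin{lem}\label{Lem2}
The set $\Sigma\cap B_R$ is connected, and in Theorem \ref{Thm1} we have $\mathrm{(a)}\Rightarrow\mathrm{(b)}\Rightarrow\mathrm{(c)}$.
\end{lem}
\begin{proof}
If $\Gamma$ and $\Gamma'$ were distinct components, some nonzero linear combination $\phi$ of $\eta_\Gamma$ and $\eta_{\Gamma'}$ would have mean zero. Then \eqref{poincare} and \eqref{energy} would give $1\le4\sigma$, which is false.

Assume (a). We claim that $u$ vanishes somewhere. If not, we may assume after a reflection that $u>0$. Let $x'=(x_1,\dots,x_n,0)$. By \eqref{ident}, $\cL|x'|^2\le2n-|x'|^2$, and also $|\nabla|x'|^2|\le2|x'|$. So $\psi(x')$ satisfies \eqref{Lpsi} as well. It follows that $\chi=\frac12-\psi(x')$ satisfies $\cL\chi\ge-2\sigma\chi$ where $\chi>0$. On the graph of $u$, the set $\{\chi\ge0\}$ is compact, and $\chi>0$ at $x'=0$ since $\psi(0)\le\sigma$. Thus $\chi/x_{n+1}$ attains a maximum $K>0$ on the graph. At the maximum point,
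\[
0\ge\cL(\chi-Kx_{n+1})\ge-2\sigma\chi+\tfrac12Kx_{n+1}=\big(\tfrac12-2\sigma\big)\chi>0 .
\]
This contradiction proves the claim. The graph therefore meets $B_R$. Its intersection with $B_R$ is open and closed in $\Sigma\cap B_R$, hence equal to it, and (b) holds with $v=\pm(0,\dots,0,1)$.

The last implication is the argument of Lemma 2.1 in \cite{W}. If $w=\langle\nn,v\rangle>0$ on the support of $\phi$, then by \eqref{ident},
\[
\int_\Sigma|A|^2\phi^2\,d\mu=\int_\Sigma\Big\langle\nabla\frac{\phi^2}{w},\nabla w\Big\rangle\,d\mu
=\int_\Sigma\Big(|\nabla\phi|^2-\Big|\nabla\phi-\frac\phi w\nabla w\Big|^2\Big)\,d\mu .\qedhere
\]
\end{proof}

Second, we bound the entropy from above. This is a localized form of Proposition 3.1 of Li and Zhao \cite{LZ}, who credit the method to work of Ge and Li on hypersurfaces in spheres.

\begin{lem}\label{Lem3}
If $\Sigma\cap B_R$ is $\frac12$-stable, then $\lambda(\Sigma)<1.01$.
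\end{lem}
\begin{proof}
Being properly embedded, $\Sigma$ bounds an open set $\Omega$ with outward normal $\nn$. The function $\varphi=\eta e^{-|x|^2/4}$ on $\Real^{n+1}$ is Lipschitz, compactly supported, radial and nonincreasing in $|x|$. For a unit vector $v$, we therefore have $\partial_v\varphi\ge0$ where $\langle x,v\rangle<0$, and $\partial_v\varphi\le0$ where $\langle x,v\rangle>0$. By the divergence theorem,
\[
\int_\Sigma\varphi\langle\nn,v\rangle=\int_\Omega\partial_v\varphi\le\int_{\{\langle x,v\rangle<0\}}\partial_v\varphi=\int_{v^\perp}\varphi\le(4\pi)^{\frac n2}.
\]
Thus $|\int_\Sigma\eta\,\nn\,d\mu|\le\lambda(\Sigma)^{-1}$. Apply \eqref{poincare} to each component of $\eta\,\nn$ and add. Since $|\nabla(\eta\,\nn)|^2=|\nabla\eta|^2+\eta^2|A|^2$, we obtain
\[
\int_\Sigma\eta^2\,d\mu-\lambda(\Sigma)^{-2}\le4\int_\Sigma\big(|\nabla\eta|^2+\eta^2|A|^2\big)\,d\mu\le8\sigma\int_\Sigma\eta^2\,d\mu .
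\]
In the last step we used \eqref{energy}, and \eqref{stable} for $\phi=\max\{\eta-\eps,0\}$ with $\eps\to0$. By Lemma \ref{Lem1},
\[
\lambda(\Sigma)^{-2}\ge(1-8\sigma)(1-2\sigma)>1-10\sigma>\tfrac{50}{51}.
\]
Hence $\lambda(\Sigma)^2<1.02<1.01^2$.
\end{proof}

Third, we bound the entropy from below. We need evolution equations whose constants do not depend on $n$, so we must avoid traces such as $H$. For a mean curvature flow $\partial_tx=-H\nn$, let $\nabla_t$ be the tangential part of $\partial_t$, acting on tangent vector fields and extended to tensors. This is Uhlenbeck's trick; compare \cite{AB}. It is a metric connection, so $\Box=\nabla_t-\Delta$ satisfies
\begin{equation}\label{norm}
\Box|T|^2=2\langle T,\Box T\rangle-2|\nabla T|^2.
\end{equation}
We write $T_1*T_2*T_3$ for any tensor obtained from $\pm T_1\otimes T_2\otimes T_3$ by permuting indices and contracting pairs of indices that belong to \emph{different} factors. An integer coefficient $N$ indicates a sum of $N$ such terms. Two applications of the Cauchy--Schwarz inequality give $|T_1*T_2*T_3|\le|T_1||T_2||T_3|$.

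\begin{lem}\label{Lem4}
If a $k$-tensor $T$ on a mean curvature flow satisfies $\Box T=|A|^2T$, then
\begin{align*}
\Box\nabla T&=(2+4k)\,A*A*\nabla T+(2+2k)\,A*\nabla A*T,\\
\Box\nabla^2T&=(7+8k)\,A*A*\nabla^2T+(8+12k)\,A*\nabla A*\nabla T\\
&\qquad+(2+2k)\big(\nabla A*\nabla A*T+A*\nabla^2A*T\big).
\end{align*}
\end{lem}
\begin{proof}
Let $(\alpha\wedge\beta)\gamma=\langle\beta,\gamma\rangle\alpha-\langle\alpha,\gamma\rangle\beta$. Over space-time, the tangent bundle $\nn^\perp$ has curvature $\mathcal R(X,Y)=\partial_X\nn\wedge\partial_Y\nn$. Since $\partial_t\nn=\nabla H$, in an orthonormal frame we have
\[
\mathcal R_{ji}=Ae_j\wedge Ae_i,\qquad \mathcal R_{ti}=\nabla H\wedge Ae_i .
\]
Coordinate vector fields satisfy $\nabla_t\partial_i=-HA\partial_i$. Hence for any $k$-tensor $U$, summing over $j$,
\begin{align*}
(\nabla_t\nabla U)(e_i)&=\nabla_i\nabla_tU+H\nabla_{Ae_i}U+\mathcal R_{ti}U,\\
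(\Delta\nabla U)(e_i)&=\nabla_i\Delta U+\nabla_{\mathrm{Ric}(e_i)}U+2\mathcal R_{ji}\nabla_jU+(\nabla_j\mathcal R)_{ji}U .
\end{align*}
By the Gauss and Codazzi equations,
\[
\mathrm{Ric}=HA-A^2,\qquad(\nabla_j\mathcal R)_{ji}=\nabla H\wedge Ae_i+Ae_j\wedge(\nabla_jA)e_i .
\]
So all terms containing $H$ or $\nabla H$ cancel in the difference:
\[
(\Box\nabla U)(e_i)=\nabla_i\Box U+\nabla_{A^2e_i}U-2(Ae_j\wedge Ae_i)\nabla_jU-\big(Ae_j\wedge(\nabla_jA)e_i\big)U .
\]
A wedge product acting on a $k$-tensor produces $2k$ terms. Therefore
\[
\Box\nabla U=\nabla\Box U+(1+4k)\,A*A*\nabla U+2k\,A*\nabla A*U .
\]
Taking $U=T$, with $\Box T=A*A*T$, gives the first formula. Taking $U=\nabla T$, with $k+1$ in place of $k$, and differentiating the first formula gives the second.
\end{proof}

\begin{lem}\label{Lem5}
If $\Sigma$ is not a hyperplane, then $\lambda(\Sigma)>1+\frac1{96}$.
\end{lem}
\begin{proof}
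\emph{Step 1: blow-up.} We pick points as in \cite{Wh}. Let $d(x,t)=\min\{1-|x|,1+t\}$, and let $N_j$ be the maximum of $d\,|A|$ on the compact set
\[
\{(x,t):\ x\in\sqrt{-t}\,\Sigma,\ |x|\le1,\ -1\le t\le-1/j\}.
\]
Say it is attained at $(X_j,t_j)$, where $|A|=Q_j\ge N_j$. Evaluating at $(X/\sqrt j,-1/j)$, for a point $X\in\Sigma$ with $A(X)\ne0$, shows that $N_j\to\infty$. For fixed $K$ and large $j$, we have $d\ge(N_j-K)/Q_j$, and hence $|A|\le Q_jN_j/(N_j-K)$, on the region $|x-X_j|\le K/Q_j$, $t_j-K/Q_j^2\le t\le t_j$.

Move $(X_j,t_j)$ to the origin and dilate parabolically by $Q_j$. By the interior estimates of \cite{EH2}, a subsequence converges smoothly to a complete two-sided immersed flow $M_t$, $t\le0$, with
\[
|A|\le1,\qquad |A|(0,0)=1,\qquad \lambda(M_t)\le\lambda(\Sigma),
\]
where area is counted with multiplicity. The curvature and entropy bounds imply that $M_t$ is proper and has bounded area ratios. By \cite{EH2}, each $\nabla^lA$ is bounded, a priori by a constant depending on $n$. This justifies the use below of the maximum principle for bounded functions, and of the weighted monotonicity formula for functions of polynomial growth; see \cite{EH1}, \cite{EH2}.

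\emph{Step 2: dimension-free derivative bounds.} We have $\Box A=|A|^2A$. By \eqref{norm} and Lemma \ref{Lem4} with $k=2$,
\begin{align*}
\Box|A|^2&\le-2|\nabla A|^2+2,\\
\Box|\nabla A|^2&\le-2|\nabla^2A|^2+32|\nabla A|^2,\\
\Box|\nabla^2A|^2&\le58|\nabla^2A|^2+76|\nabla A|^2|\nabla^2A| .
\end{align*}
We use the Bernstein--Shi method. Let $s$ be the time elapsed from an arbitrary initial time. For $0\le s\le\frac1{32}$ we have $\Box(s|\nabla A|^2+|A|^2)\le2$. The maximum principle gives $|\nabla A|^2\le34$ at $s=\frac1{32}$, and hence at all times. Consequently
\[
\Box|\nabla^2A|^2\le58|\nabla^2A|^2+2584|\nabla^2A|\le100|\nabla^2A|^2+40000 .
\]
For $0\le s\le\frac1{100}$ this gives $\Box(s|\nabla^2A|^2+|\nabla A|^2)\le400+32\cdot34<1500$, so $|\nabla^2A|^2\le100(34+15)$. Thus, everywhere on the flow,
\begin{equation}\label{shi}
|\nabla A|^2\le34,\qquad|\nabla^2A|\le70 .
\end{equation}

\emph{Step 3: the defect in the monotonicity formula.} Let
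\[
S=\langle x,\nn\rangle+2tH,\qquad\Phi=(-4\pi t)^{-\frac n2}e^{\frac{|x|^2}{4t}} .
\]
The weighted monotonicity formula of \cite{H} and \cite{EH1} reads
\begin{equation}\label{mono}
\frac d{dt}\int_{M_t}\phi\,\Phi=\int_{M_t}\Big(\Box\phi-\frac{S^2}{4t^2}\phi\Big)\Phi .
\end{equation}
From $\Box x=0$, $\Box H=|A|^2H$ and $\Box\nn=|A|^2\nn$ (componentwise), one gets the identity $\Box S=|A|^2S$ of \cite{Sm}. At $t=0$ we have $\nabla_iS=\langle x,Ae_i\rangle$, and so
\begin{equation}\label{hess}
\nabla^2S=A\quad\text{at }(0,0).
\end{equation}
We use this to show that $S$ cannot be small at slightly earlier times. Put $y_l=|\nabla^lS|$. By \eqref{norm}, \eqref{shi} and Lemma \ref{Lem4} with $k=0$,
\begin{align*}
\Box y_0^2&\le-2y_1^2+2y_0^2,\\
\Box y_1^2&\le-2y_2^2+4y_1^2+24y_0y_1,\\
\Box y_2^2&\le14y_2^2+96y_1y_2+416y_0y_2 .
\end{align*}
Fix $0<\tau\le\frac1{25}$. For $s=t+\tau\in[0,\tau]$, set
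\[
z_0=y_0,\qquad z_1=\sqrt{2s}\,y_1,\qquad z_2=\sqrt2\,s\,y_2,\qquad G=z_0^2+z_1^2+z_2^2 .
\]
In $\Box G$, the terms obtained by differentiating the powers of $s$ cancel against the two negative terms above. What remains is
\begin{align*}
\Box G&\le2z_0^2+4z_1^2+14z_2^2+24\sqrt{2s}\,z_0z_1+96\sqrt s\,z_1z_2+416\sqrt2\,s\,z_0z_2\\
&\le2z_0^2+4z_1^2+14z_2^2+8z_0z_1+20z_1z_2+24z_0z_2\ \le\ 36\,G .
\end{align*}
By \eqref{mono}, $e^{-36s}\int_{M_t}G\,\Phi$ is nonincreasing. We have $G=S^2$ at $t=-\tau$, while $G(0,0)=2\tau^2$ by \eqref{hess}. Hence
\[
\int_{M_{-\tau}}S^2\,\Phi\ge2\tau^2e^{-36\tau}.
\]
Now integrate \eqref{mono} with $\phi=1$. As $\lim_{t\to0}\int_{M_t}\Phi\ge1$ and $e^{36/25}>4$, we conclude that
\[
\lambda(\Sigma)\ge\int_{M_{-1/25}}\Phi\ge1+\frac12\int_0^{1/25}e^{-36\tau}\,d\tau=1+\frac{1-e^{-36/25}}{72}>1+\frac1{96}.\qedhere
\]
\end{proof}

Finally, suppose that (a), (b) or (c) holds. By Lemma \ref{Lem2}, all of $\Sigma\cap B_R$ is $\frac12$-stable, so Lemma \ref{Lem3} gives $\lambda(\Sigma)<1+\frac1{100}$. By Lemma \ref{Lem5}, $\Sigma$ is a hyperplane, and by \eqref{shrinker} it contains the origin. This proves Theorem \ref{Thm1}.

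\section{Proof of Theorem \ref{Thm2}}
It suffices to take $n=4$ and $m=5$, since \eqref{system} is preserved when one adds variables on which $u$ does not depend, or components that vanish. We start from a minimal cone of Lawson--Osserman type \cite{LO} found by Xu, Yang and Zhang \cite{XYZ}, who also found an entire minimal graph oscillating about it. The reduction of the self-similar equation to an ODE is due to Lee \cite{L}, who used it to construct self-expanders in the non-oscillating cases. We show that the oscillation produces self-shrinkers. A similar mechanism is known for the harmonic map heat flow; see \cite{F}.

First, we derive the ODE. Let $h:S^3\to S^2$ be the Hopf map between unit spheres. Identify $\Real^5$ with the traceless symmetric $3\times3$ matrices, and define
\[
\Psi=\sqrt{\tfrac32}\,\big(h\otimes h-\tfrac13I\big):S^3\to S^4\subset\Real^5 .
\]
Let $e_1,e_2,e_3$ be an orthonormal frame on $S^3$ with $e_1$ tangent to the Hopf fiber. The fibers are geodesics, so $d\Psi(e_1)=0$ and $\nabla^2\Psi(e_1,e_1)=0$. The map $h$ sends the geodesics in the directions $e_2,e_3$ to orthogonal great circles traversed with speed $2$. Differentiating along them gives
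\[
\langle d\Psi(e_i),d\Psi(e_j)\rangle=12\,\delta_{ij}\quad(i,j=2,3),\qquad\nabla^2\Psi(e_2,e_2)+\nabla^2\Psi(e_3,e_3)=-24\,\Psi .
\]
Let $u(x)=f(r)\Psi(x/r)$, where $r=|x|$. In the frame $\partial_r,e_1,e_2,e_3$, the metric $g$ is diagonal with entries $1+f'^2$, $1$, $1+12f^2/r^2$, $1+12f^2/r^2$. Also,
\[
D^2u(\partial_r,\partial_r)=f''\Psi,\qquad D^2u(e_i,e_i)=\frac{f'}r\Psi+\frac f{r^2}\nabla^2\Psi(e_i,e_i).
\]
Thus, away from the origin, \eqref{system} is equivalent to
\begin{equation}\label{ode}
\frac{f''}{1+f'^2}+\frac{f'}r+\frac{2rf'-24f}{r^2+12f^2}=\frac{rf'-f}2 .
\end{equation}
Put $y=f/r$, $p=f'$, $q=r^2$ and $z=p-y$, and let a dot denote $d/ds=r\,d/dr$. Then \eqref{ode} becomes
\begin{equation}\label{flow}
\dot y=p-y,\qquad\dot p=(1+p^2)\Big(b(y)\big(c(y)-p\big)+\frac q2(p-y)\Big),\qquad\dot q=2q,
\end{equation}
where
\[
b(y)=\frac{3+12y^2}{1+12y^2}\in(1,3],\qquad c(y)=\frac{8y}{1+4y^2}.
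\]
In particular,
\begin{equation}\label{zdot}
\dot z=-z+(1+p^2)\Big(b(y)\big(c(y)-y\big)+\Big(\frac q2-b(y)\Big)z\Big).
\end{equation}
The roots of $c(y)=y$ are $0$ and $\pm\kappa$, where $\kappa=\sqrt7/2$. Each root gives a solution of \eqref{flow} on which $y=p$ is constant. By \eqref{zdot} and uniqueness, on any solution with $(y,p)$ nonconstant, all zeros of $z$ are simple.

Second, we describe the solutions that are regular at $r=0$. The linearization of \eqref{flow} at the origin has eigenvalues $3$, $2$ and $-7$, and the unstable directions are $(1,4,0)$ and $(0,0,1)$. The local unstable manifold contains the $q$-axis, so it is a $C^1$ graph $p=P(y,q)$ with $P(0,q)=0$ and $P_y(0,0)=4$. Fix $0<\delta<\frac25$ so small that $3y\le P\le5y$ on $[0,\delta]^2$. For $0\le\eps\le\delta$, let $X_\eps=(y,p,q)$ be the solution of \eqref{flow} with
\[
X_\eps(0)=(\delta,P(\delta,\eps),\eps).
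\]
It depends continuously on $\eps$, and $q=\eps e^{2s}$. For $s\le0$ it stays on the unstable manifold, and so
\begin{equation}\label{back}
2y\le z\le4y,\qquad0<y\le\delta e^{2s}\qquad(s\le0).
\end{equation}
The solution $X_0$ describes the minimal graph of \cite{XYZ}. The next lemma is due to them; we include a short proof.

\begin{lem}\label{Lem6}
The solution $X_0$ exists for all $s$, its components $(y,p)$ tend to $(\kappa,\kappa)$ as $s\to\infty$, and $z$ has infinitely many zeros in $(0,\infty)$.
\end{lem}
\begin{proof}
Consider the planar system \eqref{flow} with $q=0$. Since $0\le c\le2$ for $y\ge0$, the square $[0,2]^2$ is forward invariant, and it contains the initial point. Near the origin,
\[
\tfrac d{ds}(6y+p)=3(6y+p)+O(y^2+p^2),
\]
so the forward orbit stays away from the origin. The vector field divided by $1+p^2$ has divergence $-(1+p^2)^{-1}-b(y)<0$, so there is no periodic orbit. By the Poincar\'e--Bendixson theorem, the $\omega$-limit set contains an equilibrium, which must be $(\kappa,\kappa)$. The linearization there is
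\[
\begin{pmatrix}-1&1\\-\frac94&-3\end{pmatrix},\qquad\text{with eigenvalues }-2\pm\tfrac{\sqrt5}2\,i .
\]
Hence the orbit spirals into $(\kappa,\kappa)$ and crosses the line $p=y$ infinitely often.
\end{proof}

Third, we continue $X_\eps$ to large $r$. Fix $q_*\ge12$ so large that
\begin{equation}\label{qstar}
|b(y)(c(y)-y)|\le\tfrac14\quad\text{whenever }|y-\kappa|\le1/q_* .
\end{equation}
For $\eps>0$, let $s_*(\eps)=\frac12\log(q_*/\eps)$ be the time at which $q=q_*$.

\begin{lem}\label{Lem7}
For all small $\eps>0$, the solution $X_\eps$ exists up to time $s_*(\eps)$, and its components $(y,p)$ at that time tend to $(\kappa,\kappa)$ as $\eps\to0$.
\end{lem}
\begin{proof}
Let $\xi=(y-\kappa,p-\kappa)$. Then $\dot\xi=V_0(\xi)+qV_1(\xi)$, where $V_0$ and $V_1$ are smooth and vanish at $0$. Choose an inner product for which $DV_0(0)+2I$ is skew. In the corresponding norm there are $\beta,C>0$ such that
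\[
\tfrac d{ds}\log\|\xi\|\le-1+Cq\quad\text{whenever }0<\|\xi\|\le\beta .
\]
By Lemma \ref{Lem6}, there is $s_0$ such that $\|\xi(s_0)\|<\beta e^{-Cq_*/2}$ for $\eps=0$, and hence for all small $\eps$. Since $\int_{-\infty}^{s_*}q\,ds=q_*/2$, it follows that $\|\xi(s)\|<\beta e^{-(s-s_0)}$ on $[s_0,s_*]$. As $s_*(\eps)\to\infty$, the lemma follows.
\end{proof}

\begin{lem}\label{Lem8}
There are arbitrarily small $\eps>0$ for which $X_\eps$ exists for all $s$ and $(y,p)$ is bounded.
\end{lem}
\begin{proof}
Let $\zeta=qz$. By Lemma \ref{Lem7}, for small $\eps$ we have $|y-\kappa|\le1/(2q_*)$ and $|\zeta|<1$ at time $s_*$. After that time, as long as $|\zeta|\le1$, we have $|\dot y|=|z|\le1/q$ and hence $|y-\kappa|\le1/q_*$. So $(y,p)$ stays bounded and the solution continues. Therefore either $X_\eps$ has the required properties, or there is a first time $s_1(\eps)>s_*(\eps)$ at which $|\zeta|=1$.

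Suppose that the second alternative holds for all $\eps$ in some interval $(0,\eps_0)$. By \eqref{zdot},
\[
\dot\zeta=\zeta+q(1+p^2)\Big(b(y)\big(c(y)-y\big)+\Big(\frac12-\frac{b(y)}q\Big)\zeta\Big).
\]
For $q\ge12$ we have $\frac12-b/q\ge\frac14$. So \eqref{qstar} gives $\zeta\dot\zeta\ge1$ at time $s_1(\eps)$. The exit is thus transverse, and $s_1$ is continuous on $(0,\eps_0)$.

Let $N(\eps)$ be the number of zeros of $z$ in $[0,s_1(\eps)]$. These zeros are simple, and neither endpoint is one of them. Hence $N$ is finite and locally constant, and so it is constant on $(0,\eps_0)$. On the other hand, as $\eps\to0$ we have $s_1(\eps)\to\infty$, and $X_\eps\to X_0$ on compact intervals. By Lemma \ref{Lem6}, $z$ has infinitely many simple zeros along $X_0$, and each of them persists for small $\eps$. Thus $N(\eps)\to\infty$, a contradiction.
\end{proof}

Finally, take $\eps$ as in Lemma \ref{Lem8}, and set $r=\sqrt\eps\,e^s$ and $f=ry$. Then $f$ solves \eqref{ode} on $(0,\infty)$, so $u=f(r)\Psi(x/r)$ solves \eqref{system} on $\Real^4\setminus\{0\}$, and $|Du|^2=p^2+24y^2$ is bounded. By \eqref{back} and \eqref{flow}, as $r\to0$,
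\[
f=O(r^3),\qquad f'=O(r^2),\qquad f''=\dot p/r=O(r).
\]
Hence $u$ extends to a $C^2$ solution on $\Real^4$, with $u$, $Du$ and $D^2u$ vanishing at the origin. Each component of $u$ solves a linear elliptic equation with $C^1$ coefficients, so $u$ is smooth by Schauder theory and bootstrapping. Since $Du(0)=0$ and $u$ is not constant, $u$ is not linear. This proves Theorem \ref{Thm2}. In fact we obtain infinitely many solutions of this form, because $\sqrt\eps$ is determined by $f$ as the smallest positive radius at which $f=\delta r$.

\end{document}
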